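\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.04in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem*}{The Local Extension Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\nm}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Weakly pseudoconvex CR structures]{Extension and Embedding of\\ Weakly Pseudoconvex CR Structures}
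\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth pseudoconvex CR manifold of hypersurface type is locally the pseudoconcave boundary of a complex manifold, with no assumption on its Levi rank or type. In dimension three the extension can be chosen so that a given nowhere-zero closed section of the canonical bundle extends to a holomorphic volume form. This gives the one-sided realization left open by Curry. In dimension $2n+1\ge5$ we prove that the structure embeds in $\C^{n+1}$ near every point of finite $(n-1)$-type. This includes all pseudoconvex five-manifolds of finite D'Angelo type. The index $n-1$ is optimal in every dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be a smooth CR manifold of dimension $2n+1$ and of hypersurface type, so that $T^{1,0}M$ has rank $n$. We call $M$ \emph{pseudoconvex} if its Levi form is positive semidefinite for some nowhere-zero real one-form annihilating $T^{1,0}M$. An embedded pseudoconvex hypersurface has a pseudoconvex side and a pseudoconcave side. For abstract $M$ one must ask whether these sides exist.

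\begin{problem*}
When is a neighborhood of a point of $M$ the boundary of a complex manifold lying on a prescribed side? When is it a hypersurface in $\C^{n+1}$?
\end{problem*}

Complex structures on manifolds with boundary are understood to be smooth up to the boundary.

\subsection{Origins of the Problem}
In dimension three, local embedding can fail for strongly pseudoconvex structures \cite{Nirenberg,JT}. Trautman \cite{Trautman} proposed that a nowhere-zero closed section of the canonical bundle would restore it. Curry \cite{Curry} recently disproved this, and raised the possibility that a realization on the pseudoconcave side always exists.

Strongly pseudoconvex structures are locally embeddable in dimension at least nine by Kuranishi \cite{Kuranishi}, and in dimension seven by Akahori \cite{Akahori} and Webster \cite{Webster}. These arguments exclude dimension five, where the local homotopy formula fails \cite{NR}; see \cite{GW}. Catlin \cite{Catlin94} developed the approach through one-sided extensions, under hypotheses on the numbers of positive and negative Levi eigenvalues. For an earlier extension theorem see Kiremidjian \cite{Kiremidjian}.

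The closest work on degenerate Levi forms is that of Cho. He treated structures of finite type whose Levi form has at most one degenerate eigenvalue, or has comparable eigenvalues. He extended these to the pseudoconcave side and, in dimension at least seven, embedded them \cite{Cho98,Cho02,Cho03,Cho21}. In dimension three, Catlin and Cho \cite{CC} obtained the local pseudoconcave extension without a finite type assumption.

\subsection{Main Results}
Let $\mathcal N_x\subset T^{1,0}_xM$ be the null space of the Levi form. If a section $Z$ of $T^{1,0}M$ has value $\xi\in\mathcal N_x$ at $x$, then $[Z,\bar Z]_x\in T^{1,0}M\oplus T^{0,1}M$. A real function $u$ on $M$ therefore has an intrinsic complex Hessian on $\mathcal N_x$,
\[
 Hu(\xi)=\bigl(Z\bar Zu-[Z,\bar Z]^{0,1}u\bigr)(x).
\]
We say that $M$ \emph{has $q$-barriers at $p$} if the following holds for some smooth Hermitian metric on $T^{1,0}M$ near $p$. Every neighborhood of $p$ contains a compact neighborhood $V$ of $p$, with a real function $u$ smooth near $V$, such that
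\begin{equation}\label{eq:barrier}
 u(p)>\max_{\partial V}u,\qquad
 \tr_\Pi Hu>0\quad\text{for all $x\in V$ and all complex $q$-planes }\Pi\subset\mathcal N_x .
\end{equation}

\begin{theorem}\label{thm:main}
Let $M$ be a smooth pseudoconvex CR manifold of dimension $2n+1\ge3$, and let $p\in M$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.4em]
\item A neighborhood of $p$ is the pseudoconcave boundary of a complex manifold.
\item If $n\ge2$ and $M$ has $(n-1)$-barriers at $p$, then a neighborhood of $p$ has a smooth CR embedding as a hypersurface in $\C^{n+1}$.
\end{enumerate}
\end{theorem}

There is always a smooth local embedding $z\colon(M,p)\to(\C^{n+1},0)$ whose components satisfy the CR equations to infinite order at $p$. We say that $M$ has \emph{finite $q$-type} at $p$ if, for some such $z$, the hypersurface $z(M)$ has finite $q$-type at $0$ in the sense of Catlin \cite{Catlin87}. For $q=1$ this is D'Angelo's condition \cite{DAngelo}; for the comparison when $q>1$ see \cite{BN}.

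\begin{corollary}\label{cor:type}
A smooth pseudoconvex CR manifold of dimension $2n+1\ge5$ is locally embeddable in $\C^{n+1}$ at $p$ in each of the following cases:
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item it has finite $q$-type at $p$ for some $q\le n-1$, for instance finite D'Angelo type;
\item it has property $(P_{n-1})$ near $p$: for a fixed metric and a fixed neighborhood of $p$, and for every $C$, there is a smooth function $v$ with $|v|\le1$ and $\tr_\Pi Hv\ge C$ on all $(n-1)$-planes in the Levi null spaces;
\item $p$ is an isolated weakly pseudoconvex point, of finite or infinite type.
\end{enumerate}
\end{corollary}

\begin{remark}
The index $n-1$ cannot be replaced by $n$, even in the presence of a closed section of the canonical bundle. Let $(M^3,\Omega)$ be the strongly pseudoconvex example of \cite[Theorem~1.1]{Curry}, on which every $C^1$ CR function has zero differential at the origin. The product $M^3\times\C^{n-1}$ is pseudoconvex of Levi rank one. It therefore has $n$-type two and, vacuously, $n$-barriers. It carries the nowhere-zero closed section $\Omega\wedge d\zeta_1\wedge\dots\wedge d\zeta_{n-1}$. Restricting CR functions to $M^3\times\{0\}$ shows that it is not embeddable at the origin.
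\end{remark}

Following Catlin \cite{Catlin94}, we extend the CR structure formally and then correct the extension by a term vanishing to infinite order on $M$. We work in a complete metric, as in \cite{AV}, so only interior elliptic estimates are needed. On the pseudoconvex side the torsion must be cut off, and the cutoff error is as large as the torsion itself. The main new step is to solve the linearized equation by least squares with two different weights. Data of size $e^{-g}$ then give a correction of size $e^{-g}$ and a residual of size $e^{-2g}$. The weight $g$ is built from a barrier and vanishes where the cutoff error is supported. This estimate takes the place of a homotopy formula.

\subsection{Unimodular Structures}
A complex surface with a holomorphic volume form is called \emph{unimodular}. Bryant \cite{Bryant} showed that a real analytic strongly pseudoconvex CR $3$-manifold with a real analytic nowhere-zero closed section of its canonical bundle is locally a hypersurface in such a surface. This fails for smooth data \cite[Corollary~1.5]{Curry}. The one-sided statement is true.

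\begin{theorem}\label{thm:uni}
Let $M$ be a smooth pseudoconvex CR $3$-manifold, and let $\Omega$ be a smooth nowhere-zero closed section of its canonical bundle. Then $M$ is locally the pseudoconcave boundary of a complex surface carrying a holomorphic volume form that is smooth up to $M$ and pulls back to $\Omega$.
\end{theorem}

This is the realization asked about in \cite[Remark~1.6]{Curry}. That remark is phrased in terms of Bryant's flow. We do not assert that our collar is swept out by a solution of the flow.

\section{Formal extensions and weighted norms}\label{sec:formal}

Put $N=n+1$ and $s_0=2N+4$. Unless a point is specified, \emph{flat} means vanishing to infinite order along $M$.

Choose coordinates $(x',x'')\in\R^{2n}\times\R$ on $M$ with $\partial_{x''}$ transverse to the complex tangent space. Add a real variable $t$ and put $\zeta=x''+it$. By Borel's lemma, each smooth function on $M$ has an extension with flat $\bar\zeta$-derivative, unique up to a flat function. Extend the coefficients of a frame of $T^{0,1}M$ in this way, and replace $\partial_{x''}$ by $\partial_\zeta$. Modulo flat terms, this operation respects brackets and products, and the resulting fields commute with $\partial_{\bar\zeta}$. Together with $\partial_{\bar\zeta}$ they define an almost complex structure $J_0$ that induces the CR structure and has flat Nijenhuis tensor.

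Choose a side of $M$. Take linear coordinates $x=(z_1,\dots,z_N)$ centered at $p$ such that $J_0(0)$ is standard and the chosen side is $\{t>0\}$, where now $t=\operatorname{Im}z_N$. Structures near the standard one have $(0,1)$-frames
\[
 \bar L_j=\partial_{\bar z_j}+\sum_kA_j^k\partial_{z_k},\qquad
 A=\sum_{j,k}A_j^k\,d\bar z_j\otimes\partial_{z_k}.
\]
Let $A_0$ correspond to $J_0$. By a $q$-form we mean a standard $(0,q)$-form with values in the span of the $\partial_{z_k}$. The Kodaira--Spencer bracket of forms of degrees $q,q'$ is
\[
 [u,v]=\sum_k\bigl(u^k\wedge\partial_{z_k}v-(-1)^{qq'}v^k\wedge\partial_{z_k}u\bigr).
\]
Set $\tau=\tau(A)=\bar\partial A+\frac12[A,A]$ and $D=D_A=\bar\partial+[A,\cdot\,]$. The structure is integrable exactly when its torsion $\tau$ vanishes. For every $A$ one has
\begin{equation}\label{eq:MC}
 D\tau=0,\qquad D^2u=[\tau,u],\qquad
 \tau(A+\mu)=\tau+D\mu+\tfrac12[\mu,\mu].
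\end{equation}

The Hessian $H_A\varphi(Z,\bar W)=Z\bar W\varphi-[Z,\bar W]^{0,1}\varphi$ of a real function is a Hermitian form on the $(1,0)$-vectors of $A$. On $T^{1,0}M$ the form $H_{A_0}t$ is a nonzero multiple of the Levi form. We distinguish two cases:
\begin{itemize}[leftmargin=2em]
\item the \emph{convex case}: $H_{A_0}t\le0$ on $T^{1,0}M$, $N\ge3$, and there are $(N-2)$-barriers at $p$;
\item the \emph{concave case}: $H_{A_0}t\ge0$ on $T^{1,0}M$.
\end{itemize}
Upper signs refer to the convex case. In that case we extend the metric used in \eqref{eq:barrier} to the $(1,0)$-bundle of $J_0$, and choose the coordinates to make it Euclidean at $0$. It then has an orthonormal frame $\sum_kU_{jk}(x)L_k$ with $U(0)$ the identity.

Three constants depending only on $N$ will be fixed in this order: $\varepsilon$ small, $\Lambda\ge2$ large, and $\eta$ small. Write $|\tau|_1=|\tau|+|\nabla\tau|$, in Euclidean norms, and $\tau_0=\tau(A_0)$. After a sufficiently strong dilation, and a constant rescaling of the metric, we have on the closed unit ball
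\begin{equation}\label{eq:small}
 \|A_0\|_{C^{s_0+2}}\le\eta,\qquad \|U-\mathrm{Id}\|_{C^2}\le\eta,\qquad
 |\tau_0|_1\le\tfrac14\eta|t|^7 .
\end{equation}
For $\frac12\le R\le1$ put
\[
 X=X_R=\{t>0,\ |x|<R\},\qquad d=R^2-|x|^2,\qquad
 y=-\log t+\varepsilon(1\pm|x|^2).
\]
In the convex case we always take $R=1$.

Fix a smooth function $0\le\chi\le1$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Fix a smooth function $G$ with $0\le G''\le1$, $G(r)=0$ for $r\le0$, and $G(r)=r-1$ for $r\ge2$. Then $r-1\le G(r)\le\max(r,0)$. Given numbers with $y_1\ge1$ and $y_{i+1}\ge y_i+2$, let
\[
 h(y)=(4N+20)y+\sum_iG(y-y_i).
\]
Then $h(y)/y\to\infty$, $0\le h''\le h'$, and $|h^{(k)}(y)|\le C_k(1+y)$ for $k\ge1$ and $y\ge0$. Define
\[
 \nm u_s=\nm u_{s,R}=\sum_{|\alpha|\le s}\bigl\|t^{4|\alpha|}e^{h(y)}\partial^\alpha u\bigr\|_{L^2(X_R)} .
\]
Let $\cS$ consist of the forms with $\nm{t^{-k}u}_s<\infty$ for all $k$ and $s$. The constants in Sections~\ref{sec:formal}--\ref{sec:linear} are independent of $R$ and of the $y_i$.

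\begin{lemma}\label{lem:norms}
Let $s\ge s_0$.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item Let $x_0\in X$ and $0<\ell\le\frac12t(x_0)^4$. After $B(x_0,\ell)$ is rescaled to radius one, the $H^s$ norm of the coefficients of $u$ on $B(x_0,\ell)\cap X$ is at most $C_st(x_0)^{20}\nm u_s$. In particular, $|\partial^\alpha u|\le Ct^4\nm u_{s_0}$ for $|\alpha|\le2$.
\item $\nm{t^{-20}uv}_s\le C_s(\nm u_s\nm v_{s_0}+\nm u_{s_0}\nm v_s)$.
\item If $K\ge1$ and $|\partial^\alpha\phi|\le C_\alpha K^{|\alpha|}$ for all $\alpha$, then $\nm{\phi u}_s\le C_sK^s\nm u_s$.
\item If all $\nm u_s$ are finite, then $u$ is smooth on $\overline X$ and flat. Conversely, given finitely many flat smooth forms on $\overline X$, the $y_i$ can be chosen so that these forms lie in $\cS$ and their norms $\nm\cdot_{s_0}$ are at most twice those computed with $h(y)=(4N+20)y$.
\end{enumerate}
\end{lemma}

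\begin{proof}
First take $\ell=\frac12t(x_0)^4$. On the ball, $t$ and $e^{h(y)}$ are comparable to their values at $x_0$. The rescaled norm is therefore at most $C_st^{-4N}e^{-h(y)}\nm u_s$. The rescaled sets are uniformly Lipschitz, so this norm controls the derivatives of order less than $N$ pointwise. For derivatives of order at least $N$, the rescaled $L^2$ norm does not increase when $\ell$ decreases. This proves (a) and the first part of (d). Moser's product inequality \cite[Ch.~13]{Taylor}, summed over a cover by such balls with bounded overlap, gives (b). Part (c) is the Leibniz rule.

For the converse in (d), choose $y_i$ so that the derivatives of order at most $i$ of the given forms are bounded by $e^{-2iy}$ for $y\ge y_i$. On $[y_i,y_{i+1}]$ we have $h(y)\le(4N+20+i)y$, so the forms lie in $\cS$. Discarding finitely many initial $y_i$ gives the last assertion, by dominated convergence.
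\end{proof}

\section{Weighted $L^2$ estimates}\label{sec:L2}

In this section and the next, $A=A_0+B$ with $B\in\cS$ and $\nm B_{s_0+1}\le\eta$. Thus $\|A\|_{C^2}\le C\eta$, and $A$ induces the given CR structure. We write $H=H_A$.

In the convex case put $Z_j=\sum_kU_{jk}L_k$. In the concave case put
\[
 Z_j=L_j-\frac{L_jt}{L_Nt}L_N\quad(j<N),\qquad Z_N=\varepsilon d\,L_N .
\]
Let $\bar\omega^j$ be the combinations of the $d\bar z_k$ dual to the $\bar Z_j$. We declare the $Z_j$, and likewise the forms $\bar\omega^J\otimes\partial_{z_k}$, to be orthonormal. Vector fields and $\nabla$ act on a form through its coefficients in this frame. The norms $|\tau|_1$ and $\nm\cdot_s$ keep their Euclidean meaning.

Let $e_j$ be exterior multiplication by $\bar\omega^j$, and let $\iota_j$ be its adjoint. Then
\begin{equation}\label{eq:Dframe}
 Du=\sum_je_j\bar Z_ju+O(|u|/d),\qquad
 |D^2u|\le C|\tau|_1\bigl(|\nabla u|+|u|/d\bigr).
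\end{equation}
For a smooth real function $\varphi$ on $X$, let $\delta_\varphi$ be the formal adjoint of $D$ in $L^2(e^{2\varphi}dV)$, where $dV$ is Lebesgue measure. Put
\[
 P_j=\bar Z_j-(\bar Z_j\varphi),\qquad Q_j=-Z_j-(Z_j\varphi),\qquad \varphi_{k\bar j}=H\varphi(Z_k,\bar Z_j).
\]
For $I\subset\{1,\dots,N\}$ define
\[
 \Theta^I_\varphi(v)=\sum_{j\in I}\varphi_{j\bar j}|v|^2-\sum_{j,k}\varphi_{k\bar j}\langle\iota_kv,\iota_jv\rangle .
\]
The next lemma is H\"ormander's integration by parts \cite{Hormander}. We give the proof to show that it does not use integrability.

\begin{lemma}\label{lem:bochner}
Let $u$ be a compactly supported Lipschitz form on $X$ and let $v=e^\varphi u$. Put $\mathcal G=\sum_{j\in I}\|Q_jv\|^2+\sum_{j\notin I}\|P_jv\|^2$, with norms in $L^2(dV)$. Then
\[
 \mathcal G+4\int\Theta^I_\varphi(v)\le C\int\bigl(|Du|^2+|\delta_\varphi u|^2+d^{-2}|u|^2\bigr)e^{2\varphi},
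\]
where $C$ is independent of $\varphi$.
\end{lemma}

\begin{proof}
We may assume that $u$ is smooth. Up to $O(|v|/d)$, the forms $e^\varphi Du$ and $e^\varphi\delta_\varphi u$ equal $\sum e_jP_jv$ and $\sum\iota_jQ_jv$. The difference $Q_j^*-P_j$ is a function bounded in $C^1$. Expanding $[Z_k,\bar Z_j]$ in the frame gives
\[
 [P_j,Q_k]=[Z_k,\bar Z_j]-\bar Z_jZ_k\varphi-Z_k\bar Z_j\varphi
 =-2\varphi_{k\bar j}+\sum_l(c_lP_l+c_l'Q_l).
\]
The coefficients $c_l,c_l'$ are independent of $\varphi$. They are $O(d^{-1})$ and their gradients are $O(d^{-2})$.

Write $\equiv$ for equality up to $O\bigl(\|v/d\|(\mathcal G^{1/2}+\|v/d\|)\bigr)$. If $v_1,v_2$ are coefficients of $v$ and $c$ satisfies the bounds just stated, then $(cP_lv_1,v_2)\equiv0\equiv(cQ_lv_1,v_2)$. Indeed, one of $P_l,Q_l$ occurs in $\mathcal G$, and integration by parts exchanges them. Hence
\[
 (Q_kv_1,Q_jv_2)-(P_jv_1,P_kv_2)\equiv-2(\varphi_{k\bar j}v_1,v_2).
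\]
Use this together with $\iota_ke_j+e_j\iota_k=\delta_{jk}$, and then again with $j=k\in I$. The result is
\[
 \Bigl\|\sum e_jP_jv\Bigr\|^2+\Bigl\|\sum\iota_jQ_jv\Bigr\|^2
 \equiv\sum_j\|P_jv\|^2-2\sum_{j,k}(\varphi_{k\bar j}\iota_kv,\iota_jv)
 \equiv\mathcal G+2\int\Theta^I_\varphi(v).
\]
The error is at most $\frac12\mathcal G+C\|v/d\|^2$.
\end{proof}

Write $\Theta=\Theta^I$, where $I=\{1,\dots,N\}$ in the convex case and $I=\{N\}$ in the concave case. Call the degrees $1$ and $2$ \emph{admissible} in the convex case, and only the degree $2$ in the concave case. In the convex case, the least eigenvalue of $\Theta_\varphi$ on $q$-forms is the sum of the $N-q$ smallest eigenvalues of $H\varphi$.

\begin{lemma}\label{lem:positive}
If $\varepsilon$ and then $\eta$ are small, there is $c>0$ such that, in admissible degrees,
\[
 \Theta_{\pm d^{-3}}(v)\ge cd^{-4}|v|^2,\qquad
 \Theta_{\Phi(y)}(v)\ge c\,\Phi'(y)|v|^2
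\]
for every smooth $\Phi$ with $0\le\Phi''\le3\Phi'$.
\end{lemma}

\begin{proof}
\emph{Convex case.} Let $\xi$ be a $(1,0)$-vector at $x$. Move it to the projection of $x$ on $M$, keeping its coefficients in the frame $L_j$. Subtract a multiple of $L_N$ to obtain $\xi'\in T^{1,0}M$. The matrix of $Ht$ is $O(\eta)$ in $C^1$, so
\[
 -Ht(\xi)\ge\mathcal L(\xi')-C\eta\bigl(t|\xi|^2+|\xi||\xi t|\bigr),
\]
where $\mathcal L=-Ht|_{T^{1,0}M}\ge0$. If $t_*$ is $t$ plus a nonnegative constant, it follows that
\begin{equation}\label{eq:log}
 H(-\log t_*)(\xi)\ge\frac{\mathcal L(\xi')}{t_*}+\frac{|\xi t|^2}{2t_*^2}-C\eta|\xi|^2 .
\end{equation}
Since $H|x|^2\ge\frac12$, we get $Hy\ge\varepsilon/4$ and $H(d^{-3})\ge d^{-4}$. Both assertions follow.

\emph{Concave case.} Put $\theta=\varepsilon d$, and let $v'$ be the part of $v$ not containing $\bar\omega^N$. We have $Z_jt=0$ for $j<N$ and $|Z_Nt|^2\ge\theta^2/5$. The matrix $(t_{k\bar j})_{j,k<N}$ is nonnegative on $M$, hence at least $-C\eta t$. Also $t_{N\bar j}=O(\eta\theta)$ and $t_{N\bar N}=O(\eta\theta^2)$. Therefore
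\[
 \Theta_{-\log t}(v)\ge\frac{\theta^2|v'|^2}{5t^2}
 -C\eta\Bigl(|v|^2+\frac{\theta|v'||v|}t+\frac{\theta^2|v'|^2}t\Bigr)\ge-C'\eta|v|^2 .
\]
In degree two $\sum_{j<N}|\iota_jv|^2\ge|v|^2$, so $\Theta_{-|x|^2}(v)\ge\frac12|v|^2$. Thus $\Theta_y(v)\ge\frac\varepsilon4|v|^2$.

For real $\phi$ the chain rule reads
\[
 \Theta_{\Phi(\phi)}(v)=\Phi'\Theta_\phi(v)+\Phi''\Bigl(|Z_N\phi|^2|v|^2-\Bigl|\sum_k(Z_k\phi)\iota_kv\Bigr|^2\Bigr).
\]
The last bracket lies between $-\sum_{j<N}|Z_j\phi|^2|v|^2$ and $|Z_N\phi|^2|v|^2$. For $\phi=y$ the lower bound is at least $-C\varepsilon^2|v|^2$, which gives the second assertion. For $\phi=d$ the upper bound gives $\Theta_{-d^{-3}}(v)\ge(\frac32d^{-4}-C\theta^2d^{-5})|v|^2$, which gives the first.
\end{proof}

We now introduce the two weights. Let $g\ge0$ be smooth on $\overline X$, and assume the following.
\begin{enumerate}[label=\textnormal{(H\arabic*)},leftmargin=3.2em]
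\item In the convex case, $\tr_\Pi Hg\ge0$ on every $(N-2)$-plane $\Pi$, and we put $\lambda=1$. In the concave case, $g$ is constant, and we put $\lambda=e^{-g}$.
\item There is a $1$-Lipschitz function $w\colon X\to(0,1]$ such that
\[
 w|\nabla g|+w^2|\nabla^2g|\le1,\qquad e^g|\tau|_1\le\eta\lambda t^4w .
\]
\end{enumerate}
For $0<\kappa\le1$ define
\[
 a=\pm\Lambda d^{-3}+h(y)+\Lambda\kappa e^{3y}+g,\qquad b=a+g,\qquad
 m=(d^{-2}+\kappa/t)^{-1}.
\]
For $\varphi\in\{a,b\}$ and a $q$-form $u$, put $\|u\|_\varphi^2=\int m^{2q}|u|^2e^{2\varphi}$. The corresponding formal adjoint of $D$ is
\begin{equation}\label{eq:adjoint}
 D_\varphi^*u=m^2\bigl(\delta_\varphi u+O(|\nabla\log m||u|)\bigr).
\end{equation}
With $W=d^{-4}+\kappa t^{-3}$, direct differentiation gives
\begin{equation}\label{eq:m}
 \tfrac12d^2t\le m\le\min(d^2,t/\kappa),\qquad
 m^{-2}+|\nabla\log m|^2\le CW,
\end{equation}
as well as $|\partial^\alpha\log m|\le C_\alpha(d^{-1}+t^{-1})^{|\alpha|}$ for $\alpha\ne0$. The cutoffs $\chi_\nu=\chi(1+\nu^{-1}\log(d\cdot t))$ have compact support in $X$ and tend to $1$. For fixed $\kappa$ we have $\sup m|\nabla\chi_\nu|\to0$. Hence their commutators with $D$ and $D_\varphi^*$ tend to zero in operator norm.

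\begin{proposition}\label{prop:L2}
Let $\Lambda$ be sufficiently large and let $\varphi\in\{a,b\}$. Let $u$ be a smooth form such that $u$, $Du$ and $D_\varphi^*u$ have finite $\varphi$-norm. In admissible degrees,
\begin{equation}\label{eq:coercive}
 \|u\|_\varphi\le\tfrac1{10}\bigl(\|Du\|_\varphi+\|D_\varphi^*u\|_\varphi\bigr).
\end{equation}
If $\varphi=a$, then in every degree
\begin{equation}\label{eq:Dsquare}
 \|D^2u\|_b\le C\eta\lambda\bigl(\|u\|_a+\|Du\|_a+\|D_a^*u\|_a\bigr).
\end{equation}
Both $\Lambda$ and $C$ are independent of $g$, $w$, $\kappa$ and small $\eta$.
\end{proposition}

\begin{proof}
Using $\chi_\nu$, we may assume that $u$ has compact support. Let $q$ be its degree. By Lemma~\ref{lem:positive} and (H1), $\Theta_\varphi\ge c\Lambda W$ in admissible degrees. Apply Lemma~\ref{lem:bochner} to $m^{q+1}u$. By \eqref{eq:adjoint} and \eqref{eq:m},
\[
 (4c\Lambda-C)\int Wm^{2q+2}|u|^2e^{2\varphi}\le C\bigl(\|Du\|_\varphi^2+\|D_\varphi^*u\|_\varphi^2\bigr).
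\]
Since $Wm^2$ is bounded below, this proves \eqref{eq:coercive} for large $\Lambda$. We now fix $\Lambda$.

For \eqref{eq:Dsquare}, let $\varpi=m^{q+2}d^{-1}t^4w$. We have $|\nabla a|\le C(d^{-4}+t^{-4}+w^{-1})$ and $|Ha|\le C(d^{-5}+t^{-5}+w^{-2})$. Consequently
\[
 \varpi\le m^{q+1},\qquad
 |\nabla\varpi|+\varpi\bigl(|Ha|^{1/2}+d^{-1}+|\nabla\log m|+d|\nabla a|\bigr)\le Cm^q .
\]
Apply Lemma~\ref{lem:bochner} to $\varpi u$, once with $I$ empty and once with $I=\{1,\dots,N\}$. With $v=e^a\varpi u$, this bounds every $\|P_jv\|$ and $\|Q_jv\|$ by a constant times the bracket in \eqref{eq:Dsquare}. Now $e^a\bar Z_j(\varpi u)=P_jv$ and $e^aZ_j(\varpi u)=-Q_jv-2(Z_ja)v$. Dividing each by the Euclidean length of $Z_j$ gives
\[
 e^a|\nabla(\varpi u)|\le Cd^{-1}\sum_j(|P_jv|+|Q_jv|)+C|\nabla a||v| .
\]
After multiplying by $d$, we see that the same bracket controls the $L^2$ norm of $m^{q+2}t^4we^a|\nabla u|$. Now use \eqref{eq:Dframe} and (H2).
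\end{proof}

\section{The linearized equation}\label{sec:linear}

We next solve $D\mu=-f$ up to a residual that is smaller than the data by a factor $e^{-g}$. Assume (H1) and (H2), and let $K\ge3$ satisfy $|\partial^\alpha g|\le C_\alpha K^{|\alpha|}$ for $\alpha\ne0$. In the convex case put $R'=1$. In the concave case put $R'=R-(\log K)^{-1/3}$ and assume $R'\ge\frac12$. Set
\[
 \Gamma_s=1+\nm B_{s+1}+\nm{(e^g-1)\tau}_s,\qquad
 F_s=\nm{e^gf}_s+\lambda^{-1}\nm{e^{2g}Df}_s .
\]

\begin{proposition}\label{prop:linear}
Let $\eta$ be small, depending only on $N$. Suppose $\tau_0\in\cS$ and $\Gamma_{s_0}\le3$. Let $f$ be a smooth $2$-form on $\overline X$ that vanishes near $M$ and, in the convex case, is supported in $\{|x|\le\frac12\}$. Then there is a $1$-form $\mu$, of class $\cS$ on $X_{R'}$, such that for all $s\ge s_0$
\begin{equation}\label{eq:tame}
 \nm{e^g\mu}_{s+1,R'}+\nm{e^{2g}(f+D\mu)}_{s,R'}\le C_sK^{p_s}\bigl(F_s+\Gamma_sF_{s_0}\bigr).
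\end{equation}
Here $p_s$ depends only on $s$ and $N$. The constant $C_s$ depends in addition on the $C_\alpha$ and on bounds for the $C^{s+2}$ norms of $A_0$ and $U$.
\end{proposition}

\begin{proof}
Choose $\kappa$ so small that $\Lambda\kappa e^{3y}\le1$ on $\supp f$. There $e^{a-g}\le Ce^{h(y)}$, so
\[
 \|f\|_a+\lambda^{-1}\|Df\|_b\le CF_0 .
\]

\emph{Step 1: least squares.} Complete the compactly supported smooth $1$-forms in the norm $(\|D\mu\|_b^2+\|D_a^*\mu\|_a^2+\|\mu\|_a^2)^{1/2}$. In this Hilbert space let $\mu$ minimize
\[
 \|f+D\mu\|_b^2+\|D_a^*\mu\|_a^2+\|\mu\|_a^2 .
\]
Put $E=f+D\mu$ and $\sigma=D_a^*\mu$. For every $\zeta$ in the space,
\begin{equation}\label{eq:EL}
 (E,D\zeta)_b+(\sigma,D_a^*\zeta)_a+(\mu,\zeta)_a=0 .
\end{equation}
This is a strongly elliptic system with smooth coefficients, so $\mu$ is smooth in $X$. We obtain
\begin{align}
 D\mu&=E-f,& D_a^*\mu&=\sigma,\label{eq:mu}\\
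 DE&=Df+[\tau,\mu],& D_b^*E&=-e^{-2g}(D\sigma+\mu).\label{eq:E}
\end{align}
Since $D_a^*\circ e^{2g}=e^{2g}D_b^*$, the last equation also gives
\begin{equation}\label{eq:sigma}
 D_a^*D\sigma+\sigma=-e^{2g}(D_b^*)^2E .
\end{equation}

Take $\zeta=D(\chi_\nu^2\sigma)$ in \eqref{eq:EL}. By \eqref{eq:Dsquare}, as $\nu\to\infty$,
\[
 \|D(\chi_\nu\sigma)\|_a^2+\|\chi_\nu\sigma\|_a^2
 \le C\eta\lambda\|E\|_b\bigl(\|D(\chi_\nu\sigma)\|_a+\|\chi_\nu\sigma\|_a\bigr)+o(1).
\]
Hence $\|\sigma\|_a+\|D\sigma\|_a\le C\eta\lambda\|E\|_b$. Since $e^{-g}\le\lambda$, equations \eqref{eq:E} and \eqref{eq:Dsquare} give
\begin{align*}
 \|D_b^*E\|_b&\le\lambda\bigl(\|D\sigma\|_a+\|\mu\|_a\bigr),\\
 \|DE\|_b&\le\|Df\|_b+C\eta\lambda\bigl(\|\mu\|_a+\|f\|_a+\|E\|_b+\|\sigma\|_a\bigr).
\end{align*}
We may therefore apply \eqref{eq:coercive} to $E$. For small $\eta$ it yields
\begin{equation}\label{eq:Ebound}
 \|E\|_b\le\|Df\|_b+\lambda\bigl(\|f\|_a+\|\mu\|_a\bigr).
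\end{equation}
In the convex case, \eqref{eq:coercive} in degree one gives $\|\mu\|_a\le\frac1{10}(\|f\|_a+2\|E\|_b)$. In the concave case, taking $\zeta=\mu$ in \eqref{eq:EL} gives $\|\mu\|_a^2\le|(E,f)_b|\le\lambda^{-1}\|E\|_b\|f\|_a$. Combining either inequality with \eqref{eq:Ebound}, we find
\begin{equation}\label{eq:L2bound}
 \|\mu\|_a+\|\sigma\|_a+\|E\|_b\le CF_0 .
\end{equation}

\emph{Step 2: derivatives.} For $x_0\in X_{R'}$ let $\ell$ be the value of $cd^4t^4/K$ at $x_0$, with $c$ small. Rescale $B(x_0,\ell)\subset X$ to the unit ball. Write $a_0,b_0,g_0,m_0$ for values at $x_0$. The functions $a-a_0$, $g-g_0$ and $\log(m/m_0)$ are then bounded in every $C^k$, uniformly in $x_0$, $K$ and $\kappa$. Put
\begin{gather*}
 \tilde\sigma=e^{a_0}\sigma,\qquad\tilde\mu=m_0e^{a_0}\mu,\qquad\tilde E=m_0^2e^{b_0}E,\\
 \tilde f=m_0^2e^{a_0}f,\qquad\tilde f'=m_0^3e^{b_0}Df,\qquad\tilde\tau=e^{g_0}\tau .
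\end{gather*}
Let $\cD=\ell D$ and $\cD'_\varphi=\ell m_0^{-2}D_\varphi^*$. Because $\ell\le m_0$ and $g\ge0$, equations \eqref{eq:mu}--\eqref{eq:sigma} take the form
\begin{equation}\label{eq:scaled}
\begin{gathered}
 \cD_a'\cD\tilde\sigma=O(\tilde\sigma)+\mathcal T_1\tilde E,\\
 \cD\tilde E=O(\tilde f')+\mathcal T_2\tilde\mu,\qquad
 \cD_b'\tilde E=O(\cD\tilde\sigma)+O(\tilde\mu),\\
 \cD\tilde\mu=O(\tilde E)+O(\tilde f),\qquad
 \cD_a'\tilde\mu=O(\tilde\sigma).
\end{gathered}
\end{equation}
Here $O(\cdot)$ denotes multiplication by a function bounded in every $C^k$. The operators $\mathcal T_1,\mathcal T_2$ come from $[\tau,\cdot\,]$ and its adjoint. They have order one, with leading coefficients linear in $\tilde\tau$ and lower coefficients linear in $\tilde\tau$ and $\nabla\tilde\tau$.

The leading coefficients of $\cD$ and $\cD'_\varphi$ are smooth functions of $x$ and $A$. Their lower coefficients are in addition affine in $\nabla A$. The pair $(\cD,\cD'_\varphi)$ has injective symbol. The bounds for these smooth functions and for the ellipticity constants are at most powers of $K$, since $d\ge c/K$ in the concave case. By Lemma~\ref{lem:norms}(a) and the identity $e^g\tau=\tau+(e^g-1)\tau$,
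\[
 \|A\|_{H^{k+1}}+\|\tilde\tau\|_{H^k}\le C_k\Gamma_k\qquad(k\ge s_0).
\]

Let $V_{-1}$ be the sum of the $L^2$ norms of $\tilde\mu,\tilde E,\tilde\sigma$ on the unit ball. Let $\Psi_k=\|\tilde f\|_{H^k}+\|\tilde f'\|_{H^k}$, also on the unit ball. For $k\ge0$ let
\[
 V_k=\|\tilde\sigma\|_{H^k}+\|\tilde E\|_{H^k}+\|\tilde\mu\|_{H^{k+1}},
\]
taken on the ball of radius $\frac12+2^{-k-2}$. Apply interior elliptic estimates to the three lines of \eqref{eq:scaled} in order, using only the last when $k=0$. The first bounds $\tilde\sigma$ in $H^k$ using $\tilde E$ in $H^{k-1}$. The second bounds $\tilde E$ in $H^k$ using $\tilde\sigma$ and $\tilde\mu$ in $H^k$. The third bounds $\tilde\mu$ in $H^{k+1}$.

For $k\le s_0$, Sobolev multiplication and $\Gamma_{s_0}\le3$ control all products and commutators. Thus $V_k\le CK^{p}(V_{k-1}+\Psi_k)$ for some $p$. For $k>s_0$, Moser's product and commutator inequalities add $\Gamma_k$ times the $C^2$ norms of the unknowns, which are at most $CV_{s_0}$. All constants are polynomial in the coefficient and ellipticity bounds, as one sees by freezing coefficients on balls whose radius is a negative power of $K$. By induction,
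\begin{equation}\label{eq:local}
 V_s\le C_sK^{p_s}\bigl(\Psi_s+\Gamma_s(\Psi_{s_0}+V_{-1})\bigr).
\end{equation}

Cover $X_{R'}$ by balls $B(x_0,\ell/2)$ whose doubles have bounded overlap. Square \eqref{eq:local}, multiply by $\ell^{2N}$ and sum. By \eqref{eq:L2bound}, the right side is controlled by the square of the right side of \eqref{eq:tame}. For the left side, \eqref{eq:m} gives $m^{-2}\le Cd^{-4}e^{\kappa/t^3}$, and so
\[
 d^{4s+4}m^2e^{a-g}\ge c_sK^{-p_s}e^{h(y)+\kappa/t^3}\qquad\text{on }X_{R'} .
\]
In the convex case this uses the factor $e^{\Lambda/d^3}$. In the concave case it uses $d^{-3}\le8\log K$. After increasing $p_s$ we obtain \eqref{eq:tame}. The spare factor $e^{\kappa/t^3}$ shows that $\mu\in\cS$.
\end{proof}

\section{Iteration and one-sided extensions}\label{sec:iteration}

We now remove the torsion. The outcome is the same on both sides.

\begin{proposition}\label{prop:side}
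In both the convex and the concave case, there is an integrable almost complex structure on a neighborhood of $p$ in $\{t\ge0\}$ that is smooth up to $M$ and agrees with $J_0$ to infinite order along $M$.
\end{proposition}

The iteration depends on a large number $K_0$. In the convex case we first turn a barrier into a function on $\overline X$. With \eqref{eq:small} already arranged, take $u$ as in \eqref{eq:barrier}, with $q=N-2$ and $V\subset\{|x|<\frac14\}$. After an increasing affine change, $u(0)=10$ and $u\le-7$ on $\partial V$. Compose $u$ with a smooth nondecreasing function that is the identity on $[-4,\infty)$ and equals $-5$ on $(-\infty,-6]$. Extend the result by $-5$ outside $V$, and then independently of $t$. The trace inequality still holds on the compact set $M\cap\{u\ge-3\}$. Define
\[
 \psi=u+|x|^2-\log(1+K_0^{1/2}t).
\]
Then $\psi(0)=10$, $\psi\le C$, and $|\partial^\alpha\psi|\le C_\alpha K_0^{|\alpha|/2}$ for $\alpha\neq0$. For large $K_0$,
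\begin{equation}\label{eq:thin}
 \{\psi\ge-2\}\subset\{u\ge-3,\ t\le CK_0^{-1/2}\}\subset\{|x|\le\tfrac12\}.
\end{equation}

\begin{lemma}\label{lem:psi}
There is $c>0$ such that, for all large $K_0$, one has $\tr_\Pi H_{A_0}\psi\ge c$ for every $(N-2)$-plane $\Pi$ at every point of $\{\psi\ge-2\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:log} with $t_*=t+K_0^{-1/2}$,
\[
 H_{A_0}\psi(\xi)\ge H_{A_0}u(\xi)+\mathcal L(\xi')/t_*+|\xi t|^2/(2t_*^2).
\]
Suppose the lemma fails. Along a sequence $K_0\to\infty$, take convergent points and orthonormal bases of planes whose traces have nonpositive upper limit. By \eqref{eq:thin}, $t_*\to0$ and the limit point $x$ lies in $M\cap\{u\ge-3\}$. Since $H_{A_0}u$ is bounded, $\xi t\to0$ and $\mathcal L(\xi')\to0$ for each basis vector. As $\mathcal L$ is semidefinite, the limit plane lies in $\mathcal N_x$. The trace of $Hu$ on it is nonpositive, contrary to \eqref{eq:barrier}.
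\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:side}]
Choose $h$ so that $\tau_0\in\cS$. For a constant $\beta\ge s_0+5$ to be fixed below, put
\[
 K_j=K_0^{(5/4)^j},\qquad T_j=2\beta(4/3)^j\log K_0 .
\]
Thus $e^{T_j}\ge K_j^{2\beta}$, and $e^{T_j}$ eventually exceeds every power of $K_j$. We construct $A_j=A_0+B_j$ on $X_{R_j}$, with $R_0=1$, $B_0=0$ and $B_{j+1}=B_j+\mu_j\in\cS$. Write $\tau_j=\tau(A_j)$ and $\cB_j(s)=\nm{B_j}_{s+1,R_j}$.

In the concave case let $R_{j+1}=R_j-(\log K_j)^{-1/3}$, which stays above $\frac12$ for large $K_0$. Set
\[
 g_j=3T_j,\qquad f_j=\tau_j,\qquad\cE_j(s)=\nm{e^{2g_j}\tau_j}_{s,R_j}.
\]
In the convex case let $R_j=1$, $\psi_0=\psi$ and $\psi_{j+1}=\frac32(\psi_j-3)$, so that $\psi_j=9+(3/2)^j(\psi-9)$. Set
\[
 g_j=T_jG(\psi_j),\qquad f_j=\chi(\psi_j)\tau_j,\qquad
 \cE_j(s)=\nm{e^{g_j}\chi(\psi_j+1)\tau_j}_s .
\]
As $K_0\to\infty$ we have $T_j(3/2)^jK_0^{1/2}=o(K_j)$, uniformly in $j$. For large $K_0$, the derivatives of $\psi_j$ and $g_j$ of order $k\ge1$ are therefore at most $C_kK_j^k$, with $C_k$ independent of $j$, $\beta$ and $K_0$. Also $|\nabla g_j|/K_j+|\nabla^2g_j|/K_j^2\le1$.

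The induction hypothesis is
\begin{equation}\label{eq:induction}
 \cE_i(s_0)\le K_i^{-\beta}\quad(i\le j),\qquad
 \nm{\mu_i}_{s_0+1,R_{i+1}}\le K_i^{-3}\quad(i<j).
\end{equation}

\emph{Step 1: Proposition~\ref{prop:linear} applies to $A_j$, $g_j$ and $K_j$.} For large $K_0$, \eqref{eq:induction} gives $\cB_j(s_0)\le2K_0^{-3}\le\eta$. Lemma~\ref{lem:norms}(c) gives
\begin{equation}\label{eq:Gamma}
 \Gamma_s\le1+\cB_j(s)+C_sK_j^s\cE_j(s),
\end{equation}
so $\Gamma_{s_0}\le3$. In the concave case (H1) is immediate, and (H2) holds with $w=1$ by Lemma~\ref{lem:norms}(a).

In the convex case, the matrices of $H_{A_j}\psi$ and $H_{A_0}\psi$ differ by $O(K_0^{-2})$. Lemma~\ref{lem:psi} and the convexity of $G$ then give (H1). For (H2), consider the decreasing sets $S_i=\{\psi_i\ge-1\}$, and let
\[
 w=\min\bigl(1,K_j^{-1}+\dist(\cdot,S_j)\bigr).
\]
The first inequality in (H2) holds because $\supp g_j\subset S_j$. Since $S_{i+1}=\{\psi_i\ge7/3\}$ and $|\nabla\psi_i|\le K_i$, we have $w\ge K_i^{-1}$ outside $S_i$ for every $i\le j$. We check the second inequality in three regions, using \eqref{eq:induction} and Lemma~\ref{lem:norms}(a).
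\begin{itemize}[leftmargin=2em]
\item On $S_j$ we have $e^{g_j}|\tau_j|_1\le Ct^4K_j^{1-\beta}\le t^4K_j^{-3}$, while $w=K_j^{-1}$.
\item On $S_i\setminus S_{i+1}$ with $i<j$ we have $g_j=0$. The preceding bound at stage $i$ and the bounds on $\mu_i,\dots,\mu_{j-1}$ give $|\tau_j|_1\le Ct^4K_i^{-3}$. Here $w\ge K_i^{-5/4}$.
\item Outside $S_0$ we have $g_j=0$ and $|\tau_j|_1\le\frac14\eta t^7+Ct^4K_0^{-3}$. Here $w\ge K_0^{-1}$. Also $w\ge t^3/2$, because by \eqref{eq:thin} either $\dist(\cdot,S_0)\ge t/2$ or $t^3\le K_0^{-1}$.
\end{itemize}
Thus (H2) holds for large $K_0$, independently of $j$.

\emph{Step 2: one correction.} If $\cE_j(s_0)=0$, take $\mu_j=0$. Otherwise let $f=\chi(t/\delta-2)f_j$. Since $f_j\in\cS$, both $f-f_j$ and $D(f-f_j)$ tend to zero in every norm $\nm\cdot_s$ as $\delta\to0$. Choose $\delta$ so that
\[
 \nm{e^{kg_j}(f-f_j)}_s+\nm{e^{kg_j}D(f-f_j)}_s\le\cE_j(s_0)
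 \qquad(k=1,\dots,4,\ \ s\le s_0+j).
\]
Let $\mu_j$ be given by Proposition~\ref{prop:linear}. We claim that, with new constants $C_s,p_s$ independent of $j$, $\beta$ and $K_0$,
\begin{equation}\label{eq:recursion}
 \nm{\mu_j}_{s+1,R_{j+1}}+e^{T_j}\cE_{j+1}(s)\le C_sK_j^{p_s}\bigl(\cE_j(s)+\cB_j(s)\cE_j(s_0)\bigr)
\end{equation}
for $s_0\le s\le s_0+j$. Call a quantity \emph{controlled} if it is bounded by an expression of the form on the right. Wherever $f_j=\tau_j$, \eqref{eq:MC} gives
\begin{equation}\label{eq:newtorsion}
 \tau_{j+1}=(f_j-f)+(f+D\mu_j)+\tfrac12[\mu_j,\mu_j].
\end{equation}

In the concave case $Df_j=0$. Multiply \eqref{eq:tame} by $e^{g_j}$ and use \eqref{eq:Gamma} and $\cE_j(s_0)\le1$. This shows that $\nm{e^{2g_j}\mu_j}_{s+1}$ and $\nm{e^{3g_j}(f+D\mu_j)}_s$ are controlled on $X_{R_{j+1}}$. By \eqref{eq:newtorsion} and Lemma~\ref{lem:norms}(b), so is $\nm{e^{3g_j}\tau_{j+1}}_s$. Since $3g_j-2g_{j+1}=T_j$, the claim follows.

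In the convex case, $D\tau_j=0$ gives
\[
 Df_j=\chi'(\psi_j)\sum_k(\bar L_k\psi_j)\,d\bar z_k\wedge\tau_j .
\]
This form is supported in $\{-1\le\psi_j\le0\}$, \emph{where $g_j=0$}. Hence $F_s$ is controlled. By \eqref{eq:tame} and Lemma~\ref{lem:norms}(b),(c), the norm $\nm{e^{g_j}\mu_j}_{s+1}$ is controlled, and so is the $s$-norm of $e^{2g_j}$ times the right side of \eqref{eq:newtorsion}. On the support of $\chi(\psi_{j+1}+1)$ we have $\psi_j\ge5/3$. There \eqref{eq:newtorsion} holds, and
\[
 2g_j-g_{j+1}\ge2T_j\bigl(\psi_j-1-\max(\psi_j-3,0)\bigr)\ge T_j .
\]
Lemma~\ref{lem:norms}(c), applied to $\chi(\psi_{j+1}+1)e^{T_j+g_{j+1}-2g_j}$ and to $e^{-g_j}$, now proves \eqref{eq:recursion}.

Fix $\beta=p_{s_0}+s_0+5$. For large $K_0$, \eqref{eq:recursion} with $s=s_0$ gives
\[
 \nm{\mu_j}_{s_0+1,R_{j+1}}\le K_j^{-3},\qquad \cE_{j+1}(s_0)\le K_j^{-2\beta}\le K_{j+1}^{-\beta}.
\]
This is \eqref{eq:induction} at the next stage.

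\emph{Step 3: starting the induction.} In the convex case the dilation, the barrier and $h$ are fixed before $K_0$. The factor $e^{g_0}$ is bounded by a power of $K_0$. By \eqref{eq:thin} and $\tau_0\in\cS$, the number $\cE_0(s_0)$ decays faster than every power of $K_0$. So \eqref{eq:induction} holds for $j=0$ when $K_0$ is large.

In the concave case the lower bound required of $K_0$ depends only on $N$, so we fix $K_0$ first. Since $\tau_0$ is flat, a further dilation makes its $s_0$-norm with $h(y)=(4N+20)y$ as small as we wish, and preserves \eqref{eq:small}. We then choose $h$ by Lemma~\ref{lem:norms}(d).

\emph{Step 4: convergence.} Fix $s\ge s_0$ and put $Y_j=\cB_j(s)+K_j^{p_s+1}\cE_j(s)$, which is finite. Both $e^{-T_j}$ and, by \eqref{eq:recursion}, $\cE_j(s_0)$ decay faster than every power of $K_j$. For large $j$, \eqref{eq:recursion} therefore gives
\[
 \nm{\mu_j}_{s+1,R_{j+1}}\le CY_j/K_j,\qquad Y_{j+1}\le(1+C/K_j)Y_j .
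\]
Hence $Y_j$ is bounded and $B_j$ converges in $\nm\cdot_{s+1,1/2}$. This holds for every $s$, so the limit $B_\infty$ is smooth and flat by Lemma~\ref{lem:norms}(d). Since $\cE_j(s_0)\to0$, the torsion of $A_0+B_\infty$ vanishes on $X_{1/2}$ in the concave case, and on $\{\psi>9\}$ in the convex case. Each is a one-sided neighborhood of the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is the concave case of Proposition~\ref{prop:side}. For (ii), apply that proposition on both sides, starting from the same $J_0$. The two structures agree with $J_0$ to infinite order on $M$. They thus form a smooth integrable structure on a full neighborhood of $p$. The Newlander--Nirenberg theorem \cite{NN} provides smooth holomorphic coordinates, whose restriction to $M$ is the required embedding.
\end{proof}

\section{Barriers at points of finite type}\label{sec:type}

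We use the following form of Catlin's construction of weights \cite[Theorem~9.2]{Catlin87}. Let $\{\rho<0\}\subset\C^N$ be a smoothly bounded pseudoconvex domain, of finite $q$-type at the boundary point $0$. Then there are a neighborhood $\mathcal U$ of $0$ and a number $\gamma>0$ with the following property. For every small $\delta>0$ there is a smooth real function on $\mathcal U\cap\{-\delta<\rho<0\}$, bounded by one in absolute value, whose complex Hessian has trace at least $\delta^{-\gamma}$ on every $q$-plane.

The hypersurface $z(M)$ used to define the type of $M$ need not be pseudoconvex. We correct this by a flat perturbation.

\begin{proposition}\label{prop:type}
If $M$ is pseudoconvex and of finite $q$-type at $p$, then it has $q$-barriers at $p$.
\end{proposition}

\begin{proof}
Let $z(M)=\{\rho_0=0\}$. The CR structure induced by $z$ agrees with the given one to infinite order at $p$. So, for the appropriate sign of $\rho_0$, there is a nondecreasing function $e\ge0$ with $e(r)=O(r^\infty)$ such that near $0$
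\[
 \partial\bar\partial\rho_0(\xi,\bar\xi)\ge-\bigl(e(|z|^2)+C|\rho_0|\bigr)|\xi|^2-C|\xi||\partial\rho_0(\xi)| .
\]
We may assume $e(r)>0$ for $r>0$. Let $k\ge0$ be smooth, supported in $[1,2]$, and of integral one. Define $F$ by $F(0)=0$ and $F'(r)=2\int e(r\vartheta)k(\vartheta)\,d\vartheta$. Then $F$ is smooth, convex and flat at $0$, and $F'\ge2e$.

Put $\rho=\rho_0+F(|z|^2)$. If $\rho=0$ and $\partial\rho(\xi)=0$, then $|\rho_0|\le|z|^2F'$ and $|\partial\rho_0(\xi)|\le|z||\xi|F'$. Hence
\[
 \partial\bar\partial\rho(\xi,\bar\xi)\ge\bigl(\tfrac12-C|z|\bigr)F'(|z|^2)|\xi|^2 .
\]
Thus $\{\rho=0\}$ is pseudoconvex near $0$, and strongly so away from $0$. In particular it agrees near $0$ with the boundary of a smoothly bounded pseudoconvex domain. It has finite $q$-type, since $\rho$ and $\rho_0$ have the same Taylor series.

Normalize $|\nabla\rho(0)|=1$. Translate Catlin's function by $\delta/2$ in the direction of the outward normal at $0$, and mollify it at scale $\delta/100$. On a fixed smaller neighborhood of $0$ this gives a function $v_\delta$, defined where $|\rho|<\delta/4$. It has the same bound and the same trace inequality, and its $C^2$ norm is $O(\delta^{-2})$.

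Give $T^{1,0}M$ the metric $|\xi|^2=\sum|\xi z_k|^2$. For small $r$ let $V=\{|z|\le r\}\subset M$ and $\delta=r^{3/\gamma}$. Since $F$ is flat at $0$, we have $z(V)\subset\{|\rho|<\delta/4\}$. Define
\[
 u=v_\delta\circ z-3|z|^2/r^2 .
\]
Then $u(p)\ge-1$, while $u\le-2$ on $\partial V$. The $z_k$ are CR to infinite order at $p$. By the chain rule, $H(v_\delta\circ z)$ therefore differs on the null spaces from the pullback of $\partial\bar\partial v_\delta$ by $O(r^\infty\delta^{-2})=O(r^\infty)$. So $\tr_\Pi Hu\ge r^{-3}-Cr^{-2}>0$ for small $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:type}]
A $q$-barrier with $q\le n-1$ is an $(n-1)$-barrier, so (a) follows from Proposition~\ref{prop:type} and Theorem~\ref{thm:main}. For the other cases take coordinates $x$ on $M$ centered at $p$, and let $V=\{|x|\le r\}$. In (b) use $u=v-3|x|^2/r^2$, with $C$ large depending on $r$. In (c) use any $u$ that equals $|x|^2$ near $p$ and is negative on $\partial V$.
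\end{proof}

\section{Extending the volume form}\label{sec:volume}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
Here $N=2$. Write $\Omega$ locally as the differential of a one-form. Extend the coefficients of that form as in Section~\ref{sec:formal}, replace $dx''$ by $d\zeta$, and let $\Omega_0$ be the differential of the result. Then $\Omega_0$ is closed and pulls back to $\Omega$. Its contractions with the $(0,1)$-fields of $J_0$ are flat. If $\Omega'$ is its $(2,0)$-part, it follows that $\Omega_0-\Omega'$ and $\Omega_0\wedge\Omega_0$ are flat, and that $\Omega'(0)\ne0$.

Work in the concave case with $A=A_0$ and $R=1$, dilating so that $\Omega'$ has no zeros. Choose $h$ so that the coefficients of the two flat forms lie in $\cS$. On scalar forms in $d\bar z_1,d\bar z_2$ let $\mathsf D=\sum_jd\bar z_j\wedge\bar L_j$. For such a one-form $\alpha$ we have $\Omega'\wedge d\alpha=\Omega'\wedge\mathsf D\alpha$. The equation $(\Omega_0+d\alpha)^2=0$ thus reads
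\begin{equation}\label{eq:volume}
 2\Omega'\wedge\mathsf D\alpha+\Omega_0^2+2(\Omega_0-\Omega')\wedge d\alpha+d\alpha\wedge d\alpha=0 .
\end{equation}

Lemmas~\ref{lem:bochner} and~\ref{lem:positive} apply to $\mathsf D$, since it satisfies the first formula in \eqref{eq:Dframe}. For $\varphi=h(y)-\Lambda d^{-3}$ with $\Lambda$ large, they give $\|e^\varphi u\|\le C\|e^\varphi\delta_\varphi u\|$ on compactly supported forms of top degree. The Riesz theorem therefore provides a linear map $f\mapsto u$ with $\mathsf D\delta_\varphi u=f$ and $\|e^\varphi u\|\le C\|e^\varphi f\|$. Put $\alpha=\delta_\varphi u$. Interior estimates on balls of radius $\ell=ct^4$ give
\begin{equation}\label{eq:inverse}
 \nm u_{s_0+2,3/4}+\nm{t^8d\alpha}_{s_0,3/4}\le C\nm f_{s_0,1}.
\end{equation}

Let $\phi$ be a cutoff supported in $\{|x|\le\frac12\}$ and equal to one near $0$. Let $\phi_\delta=\chi(1-t/\delta)$. Define a map $f\mapsto\hat f$ by
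\[
 -2\Omega'\wedge\hat f=\phi\bigl(\phi_\delta\Omega_0^2+2\phi_\delta(\Omega_0-\Omega')\wedge d\alpha+d\alpha\wedge d\alpha\bigr).
\]
The forms $\phi_\delta\Omega_0^2$ and $\phi_\delta(\Omega_0-\Omega')$ tend to zero in $\nm\cdot_{s_0}$ as $\delta\to0$. By \eqref{eq:inverse} and Lemma~\ref{lem:norms}(b), the map is a contraction of any sufficiently small ball in this norm, once $\delta$ is small enough. Its fixed point gives a solution $\alpha$ of \eqref{eq:volume} near $0$.

It remains to prove smoothness up to $M$. On each rescaled ball of radius $\ell$, the fixed point equation is a second-order equation for $\ell^{-2}u$ whose coefficients are bounded in every $C^k$, uniformly in the ball. By \eqref{eq:inverse} and Lemma~\ref{lem:norms}(a), $\ell^{-2}u$ is small in $C^3$. The linearization is then a small perturbation of $\ell^2\mathsf D\delta_\varphi$ and is uniformly elliptic. Differentiating the equation and applying Schauder estimates bounds all rescaled derivatives of $\ell^{-2}u$ uniformly. Moreover $|u|\le Ct^{-4N}e^{-h(y)}=O(t^\infty)$. By interpolation every derivative of $u$ is $O(t^\infty)$. Hence $\alpha$ is smooth up to $M$ and flat.

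The form $\widetilde\Omega=\Omega_0+d\alpha$ is closed and pulls back to $\Omega$. Near $0$ it satisfies $\widetilde\Omega\wedge\widetilde\Omega=0$ and $\widetilde\Omega\wedge\overline{\widetilde\Omega}\ne0$. Its kernel is therefore the $(0,1)$-bundle of a complex structure for which $\widetilde\Omega$ is a holomorphic volume form. This structure agrees with $J_0$ to infinite order on $M$, so it induces the given CR structure and has $M$ as pseudoconcave boundary.
\end{proof}

\end{document}
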